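\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\defn}[1]{\emph{#1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cor}{cor}
\setlist[enumerate]{label=\roman*)}

\title{Inscribability Is Rare for Higher-Dimensional Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{inscribability, circumscribability, Delaunay triangulation, enumeration}
\subjclass[2020]{Primary 52B11; Secondary 52B05, 52C45}

\begin{document}

\begin{abstract}
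Nearly all simplicial $4$-polytopes with ten vertices can be inscribed in a sphere, and Padrol and Ziegler asked whether this persists as the number of vertices grows. We show that the opposite holds in every dimension $d\geq4$: the proportion of inscribable types among the $d$-polytopes with $n$ vertices, or among the simplicial ones, is $n^{-(\lfloor d/2\rfloor-1+o(1))n}$.

Replacing the sphere by another algebraic hypersurface does not help. For almost every $d$-polytope, a hypersurface through the vertices of any realization has degree at least $n^{1/d}$, up to a polylogarithmic factor. This is optimal, since any $n$ points lie on a hypersurface of degree $O(n^{1/d})$.

Moreover, we prove that there are only $n^{O(dn)}$ inscribable simple $d$-polytopes with $n$ facets, and that for each $k$ almost no simplicial polytope can be realized with its $k$-faces tangent to a sphere.
\end{abstract}

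\maketitle

\section{Introduction and background}

A polytope is \defn{inscribable} if some polytope of the same combinatorial type has all of its vertices on a sphere. Steiner's problem of 1832 asks whether every $3$-polytope can be inscribed in, or circumscribed about, a sphere or some other quadric \cite[Problem~77]{Steiner}. For the sphere, Steinitz found counterexamples \cite{Steinitz}, and Hodgson, Rivin and Smith characterized the inscribable $3$-polytopes by a linear program \cite{HRS}. The typical behavior in dimension three is also known. Smith showed that almost all simplicial $3$-polytopes are neither inscribable nor circumscribable, because a large random planar triangulation contains a fixed obstruction; see \cite{Smith} and \cite[Section~2]{PZ}.

In higher dimensions, the known results point both ways. Gonska and Ziegler determined which stacked polytopes are not inscribable \cite{GZ}. Chen and Padrol proved that large cyclic polytopes are not circumscribable \cite{CP}. Doolittle, Labb\'e, Lange, Sinn, Spreer and Ziegler derived a forbidden subposet from Miquel's theorem, and with it the first $f$-vector that no inscribed polytope attains \cite{DLLSSZ}. On the other side, Gonska and Padrol constructed $(n!)^{\lfloor d/2\rfloor-o(1)}$ labeled inscribable $d$-polytopes with $n$ vertices, which at the time matched the best lower bound for all polytopes \cite{GoP}. Firsching inscribed $161\,978$ of the $162\,004$ simplicial $4$-polytopes with ten vertices \cite[Theorem~25]{Firsching}. These data led Padrol and Ziegler to ask whether most simplicial $4$-polytopes with $n$ vertices are inscribable as $n\to\infty$ \cite[Section~2]{PZ}.

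In this article, we answer Steiner's question for the typical polytope of each dimension $d\geq4$. In particular, the question of Padrol and Ziegler has a negative answer. Throughout, $d\geq 4$ is fixed and $n\to\infty$. A property holds for \defn{almost every} polytope in a class if the proportion of combinatorial types with $n$ vertices that have it tends to~$1$.

\begin{thmintro}\label{thm:A}
Among the combinatorial types of $d$-polytopes with $n$ vertices, the proportion of inscribable ones is
\[
n^{-(\lfloor d/2\rfloor-1+o(1))\,n},
\]
and their number is $n^{(d(\lfloor d/2\rfloor-1)+o(1))\,n}$. Both statements also hold for simplicial $d$-polytopes.
\end{thmintro}

By stereographic projection \cite{Brown}, this also counts Delaunay triangulations. For example, $n$ points in general position in $\R^3$ give rise to $n^{(4+o(1))n}$ combinatorial types of them.

Steiner allowed arbitrary quadrics, and one may allow hypersurfaces of higher degree as well. By linear algebra, any $n$ points in $\R^d$ lie on a hypersurface of degree $O(n^{1/d})$. For a typical polytope, the freedom to choose a realization hardly improves on this.

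\begin{thmintro}\label{thm:B}
There is a constant $C=C(d)$ such that almost every $d$-polytope, and almost every simplicial $d$-polytope, has the following properties in each of its realizations.
\begin{enumerate}
\item No hypersurface of degree at most $n^{1/d}/(\log n)^C$ contains all $n$ vertices.
\item No quadric contains more than $Cn\log\log n/\log n$ vertices.
\end{enumerate}
\end{thmintro}

The main examples of \cite{DLLSSZ} are simple polytopes, and for these the sphere is much more restrictive. The exponent in the count of Theorem~\ref{thm:A} is quadratic in $d$, whereas the next one is linear.

\begin{thmintro}\label{thm:C}
There are at most $n^d(2dn)^{dn}$ types of inscribable simple $d$-polytopes with $n$ labeled facets. Dually, the same bound holds for circumscribable simplicial $d$-polytopes with $n$ labeled vertices.
\end{thmintro}

Schulte interpolated between the two halves of Steiner's problem by asking for realizations with all $k$-faces tangent to a sphere \cite{Schulte}. Types that admit one are \defn{$k$-scribable}. Every $3$-polytope is $1$-scribable by the circle packing theorem. In higher dimensions, no choice of $k$ works even for a positive proportion of simplicial polytopes.

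\begin{thmintro}\label{thm:D}
For each $0\leq k\leq d-1$, the proportion of $k$-scribable types among the simplicial $d$-polytopes with $n$ vertices is at most $n^{-(\lfloor d/2\rfloor-1-o(1))n}$. In particular, almost no simple $d$-polytope with $n$ facets is inscribable.
\end{thmintro}

The proofs do not locate a forbidden subposet. They show instead that each coordinate of a vertex contributes a factor of about $n^{\lfloor d/2\rfloor-1}$ to the number of types, so that confining the vertex to a hypersurface loses one such factor. To turn this into a proportion, we also need to estimate the number of all labeled polytopes. The published bounds, $(n!)^{d-2-o(1)}$ from below \cite{PPS} and $(n!)^{d^2+o(1)}$ from above \cite{GP,Alon}, are too far apart for this, so we run our arguments both with and without the sphere.

Several ingredients are borrowed. Counting polytopes by sign vectors of polynomials is due to Goodman and Pollack \cite{GP} and Alon \cite{Alon}. To reduce the number of polynomials, we use Clarkson's random sampling \cite{Clarkson}, a version of Matou\v{s}ek's shallow cuttings \cite{Matousek}, and the reweighting technique of Chazelle and Welzl \cite{CW}. The proof of Theorem~\ref{thm:C} combines gift wrapping \cite{CK} with Heintz's use of the B\'ezout inequality \cite{Heintz}. The idea of moving one parameter through a long sequence of flips, which enters our construction, appears in the work of Padrol, Philippe and Santos \cite{PPS}.

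\medskip
\noindent\textbf{Outline.}
Section~\ref{sec:background} fixes notation and collects the results we quote. In Section~\ref{sec:circ}, we prove Theorem~\ref{thm:C}. In Section~\ref{sec:upper}, we bound the number of polytopes whose vertices satisfy algebraic conditions. In Section~\ref{sec:lower}, we construct many polytopes, on and off the sphere. Section~\ref{sec:typical} deduces Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:D}, and Section~\ref{sec:questions} lists three questions that our methods leave open.

\section{Inscribability and sign vectors}\label{sec:background}

In this section, we set up the counting problem. We refer to \cite{Gruenbaum} for polytopes and to \cite{OM} for oriented matroids.

\subsection{Labeled types}
The \defn{labeled type} of a polytope with vertices $p_1,\dots,p_n$ is the family of subsets of $[n]$ that index the vertex sets of its faces. A polytope is \defn{$k$-scribed} if the affine hull of each $k$-face meets the unit sphere in a single point, and this point lies in the relative interior of the face. The cases $k=0$ and $k=d-1$ are the inscribed and the circumscribed polytopes. A \defn{hypersurface of degree at most $\delta$} is the zero set of a nonzero real polynomial of degree at most $\delta$.

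We put
\[
m:=\lfloor d/2\rfloor\geq2,\qquad c:=m+d(m-1).
\]
Logarithms are natural, implied constants depend only on $d$, and $n$ is sufficiently large. We write $f\lesssim g$ if $f\leq g\cdot(\log n)^{O(n)}$. This relation absorbs factors $2^{O(n)}$, and in particular factors $n^{O(n/\log n)}$.

\begin{lemma}\label{lem:classic}\leavevmode
\begin{enumerate}
\item A polytope is circumscribable if and only if its dual is inscribable.
\item A polytope of dimension at most $d$ with at most $s$ facets has $O(s^m)$ complete flags, and each of its pulling triangulations has $O(s^m)$ simplices.
\end{enumerate}
\end{lemma}

\begin{proof}
For i), see \cite[Section~13.5]{Gruenbaum} and \cite{CP}. For ii), pull the vertices of the dual to obtain a simplicial polytope. This triangulates the boundary, so the number of flags does not decrease, and afterwards it is $O(s^m)$ by the Upper Bound Theorem \cite{McMullen}. Each maximal simplex of a pulling triangulation consists of the first vertices of the faces in some flag.
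\end{proof}

Combinatorial automorphisms act freely on flags, so a $d$-polytope with $n$ vertices has $n^{O(1)}$ of them. Each unlabeled type therefore gives between $n!/n^{O(1)}$ and $n!$ labeled types. Thus labeled and unlabeled proportions agree up to a polynomial factor, and we work with labeled types from now on.

\subsection{Sign vectors}
The \defn{sign vector} of a list of real functions at a point records which of them are positive, zero or negative there.

\begin{lemma}\label{lem:algebra}\leavevmode
\begin{enumerate}
\item Let $Z\subseteq\R^K$ be a real algebraic set of dimension at most $D\geq1$, defined by polynomials of degree at most $\delta$. A list of at most $M$ polynomials of degree at most $\delta$, where $M\geq D$, has at most $(4eM/D)^D(2\delta)^K$ sign vectors on $Z$.
\item Let $X\subseteq\CC^K$ be an irreducible variety, and let $g$ be a polynomial that does not vanish identically on $X$. The irreducible components of $X\cap\{g=0\}$ have smaller dimension than $X$, and their degrees sum to at most $\deg g\cdot\deg X$.
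\item If a real matrix $A$ has full column rank, then the signs of its maximal minors determine the set of sign vectors of the vectors $A\alpha$.
\end{enumerate}
\end{lemma}

Part i) follows from the bound $\sum_{j\leq D}\binom Mj4^j\delta(2\delta-1)^{K-1}$ of Basu, Pollack and Roy \cite{BPR}. Part ii) is the B\'ezout inequality \cite{Heintz}. Part iii) says that a chirotope determines its covectors \cite[Chapter~3]{OM}.

\section{Circumscribability of simplicial polytopes}\label{sec:circ}

In this section, we prove Theorem~\ref{thm:C}. In an arbitrary simple polytope, one finds the far end of an edge by comparing inequalities. In an inscribed one, an equation identifies it.

Let $P$ be a simple $d$-polytope inscribed in the unit sphere, with facet hyperplanes $H_1,\dots,H_n$. After a rotation, each $H_i$ is the graph of an affine function of $x_1,\dots,x_{d-1}$. The coefficients of these functions form a point $z(P)\in\R^{dn}$. We identify each face of $P$ with the set of facets containing it, so that the type of $P$ is given by the family of $d$-subsets of $[n]$ that are vertices.

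For a $d$-subset $S$, the homogenized equations of the $H_i$ with $i\in S$ form a $d\times(d+1)$ matrix. Let $\xi_0,\dots,\xi_d$ be its signed maximal minors, where $\xi_0$ belongs to the homogenizing coordinate. Then
\[
g_S:=\xi_1^2+\dots+\xi_d^2-\xi_0^2
\]
is a polynomial of degree at most $2d$ on $\R^{dn}$.

\begin{lemma}\label{lem:edge}
Let $R$ be an edge of $P$ and $v\in[n]\setminus R$. Then $R\cup\{v\}$ is a vertex of $P$ if and only if $g_{R\cup\{v\}}(z(P))=0$.
\end{lemma}

\begin{proof}
The $d-1$ hyperplanes of $R$ meet in the line spanned by the edge, and $H_v$ does not contain this line. By Cramer's rule, $(\xi_0:\dots:\xi_d)$ is the projective intersection point of the line with $H_v$. So the polynomial vanishes exactly if this point lies on the sphere. The line meets the sphere only in the two endpoints of the edge. Since $P$ is simple, an endpoint lies on $H_v$ exactly if it is the vertex $R\cup\{v\}$.
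\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Fix a $d$-set $S_0$. For every inscribable simple type $T$ with $S_0\in T$, fix an inscribed realization as above, with coefficient vector $z_T$. For an irreducible variety $X\subseteq\CC^{dn}$, let $\mathcal T(X)$ be the set of these types with $z_T\in X$. We claim that
\[
|\mathcal T(X)|\leq(2dn)^{\dim X}\deg X.
\]
The theorem follows by taking $X=\CC^{dn}$ and summing over $S_0$.

We use induction on $\dim X$ and may assume that $|\mathcal T(X)|\geq2$. Let $K$ be the set of vertices common to all types in $\mathcal T(X)$. It contains $S_0$ and is a proper subset of some $T_1\in\mathcal T(X)$. The graph of $T_1$ is connected, so it has an edge $R$ joining a vertex $S\in K$ to a vertex outside~$K$.

In every $T\in\mathcal T(X)$, the set $R$ is an edge with endpoint $S$, because $T$ is simple. Let $R\cup\{v(T)\}$ be its other endpoint. By the choice of $R$, the function $T\mapsto v(T)$ is not constant. For each of its values $v$, Lemma~\ref{lem:edge} shows that $g_{R\cup\{v\}}$ vanishes at $z_T$ if $v(T)=v$ and does not vanish there otherwise. Hence $\dim X>0$, and the points $z_T$ are covered by at most $n$ proper intersections of $X$ with hypersurfaces of degree at most $2d$. By Lemma~\ref{lem:algebra}~ii) and induction,
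\[
|\mathcal T(X)|\leq n\cdot 2d\deg X\cdot(2dn)^{\dim X-1}.\qedhere
\]
\end{proof}

\section{Polytopes with algebraically constrained vertices}\label{sec:upper}

The type of a polytope is determined by the signs of $\binom n{d+1}$ determinants. In this section, we show that about $n^m$ determinants suffice once a short \emph{record} of the polytope is known. We then count their sign vectors on algebraic sets of small dimension.

\subsection{Masks}
Let $U$ be a set of at most $n^d$ affine functions on $\R^d$. Write $\sigma(p)\in\{+,0,-\}^U$ for their sign vector at $p$, and $\Sigma$ for the set of all these sign vectors. Then $|\Sigma|=n^{O(1)}$. A \defn{mask} is a vector $\pi\in\{+,0,*\}^U$. It \defn{covers} $\sigma$ if the two agree wherever $\pi$ has no star. Let $\pi^*\subseteq U$ be the set of stars of $\pi$, and $\sigma^-\subseteq U$ the set of negative entries of $\sigma$. The following is a form of the shallow cutting lemma \cite{Matousek}.

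\begin{lemma}\label{lem:masks}
For every probability measure $w$ on $U$, there is a set $\Pi(\Sigma,w)$ of at most $n^m\log^3n$ masks such that each $\sigma\in\Sigma$ is covered by some $\pi\in\Pi(\Sigma,w)$ with
\begin{equation}\label{eq:mask}
w(\pi^*)\leq\bigl(w(\sigma^-)+1/n\bigr)\log^3n.
\end{equation}
\end{lemma}

\begin{proof}
Let $t=\lceil\log^2n\rceil$, and let $s\leq n$ be a power of two. Draw $t$ independent samples, each consisting of $s$ independent $w$-random elements of $U$. A given sample misses $\sigma^-$ with probability at least $1/2$ if $w(\sigma^-)\leq1/(2s)$, and with probability at most $e^{-t}$ if $w(\sigma^-)>t/s$. Since $|\Sigma|(2^{-t}+te^{-t})<1$, we can fix the samples so that, for all $\sigma\in\Sigma$,
\begin{enumerate}[label=\alph*)]
\item if $w(\sigma^-)\leq1/(2s)$, then some sample misses $\sigma^-$;
\item if some sample misses $\sigma^-$, then $w(\sigma^-)\leq t/s$.
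\end{enumerate}

Let $\Delta$ be a simplex in which all sign vectors of $\Sigma$ occur. For each sample $S$, take a pulling triangulation of the polytope $\{p\in\Delta: u(p)\geq0\text{ for all }u\in S\}$. Each of its $O(s^m)$ simplices, of any dimension, defines a mask as follows. Put a star at $u$ if $u$ is negative at a vertex of the simplex. Otherwise $u$ has constant sign on the relative interior of the simplex, and we enter this sign. By b), the stars have weight at most $(d+1)t/s$. By a), these masks cover every $\sigma$ with $w(\sigma^-)\leq1/(2s)$.

Collect the masks for all $s$, and add the mask consisting only of stars. This gives $O(tn^m)$ masks. Given $\sigma$, put $\varepsilon=w(\sigma^-)+1/n$. If $\varepsilon>1/2$, the added mask satisfies \eqref{eq:mask}. Otherwise, use the power of two with $1/(4\varepsilon)<s\leq1/(2\varepsilon)$ to obtain $w(\pi^*)\leq4(d+1)t\varepsilon$.
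\end{proof}

The conclusion refers only to $\Sigma$ and $w$. We fix one ordered set $\Pi(\Sigma,w)$ for each such pair.

\subsection{The record of a polytope}
Let $Q$ be a $d$-polytope with $n$ vertices, and put $r=\lfloor n/\log n\rfloor$. We consider labelings $p_1,\dots,p_n$ of the vertices with the following property:
\begin{equation}\label{eq:net}
\parbox{0.85\textwidth}{$Q_0:=\conv(p_1,\dots,p_r)$ is $d$-dimensional, and every open halfspace disjoint from $Q_0$ contains at most $\log^4n$ vertices of $Q$.}
\end{equation}
Such labelings exist. Indeed, choose $d+1$ affinely independent vertices, and $r-d-1$ further vertices at random. Halfspaces cut out $n^{O(1)}$ sets of vertices, and a set with more than $\log^4n$ elements is missed with probability $e^{-\Omega(\log^3n)}$.

Write $\hat p=(1,p)$. For each $d$-subset $I=\{i_1<\dots<i_d\}$ of $[r]$, consider the affine function $u_I(p)=\det(\hat p_{i_1},\dots,\hat p_{i_d},\hat p)$. For each facet of $Q_0$, take the lexicographically first $I$ that spans it, and choose the sign that makes $\pm u_I$ nonnegative on $Q_0$. Let $U$ be the set of these functions, indexed by the sets $I$, and let $\Sigma$ be its set of sign vectors.

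The affine functions that are nonnegative on $Q_0$ form the cone generated by $U$. This is the cone over the dual of $Q_0$. Pulling in lexicographic order divides it into $O(n^m)$ simplicial cones generated by elements of $U$, which we call \defn{cells}.

The \defn{record} of the labeled polytope has two parts.

\smallskip
\noindent\textbf{First part.} This lists the signs of the maximal minors of two matrices. One has rows $\hat p_1,\dots,\hat p_r$. The rows of the other are the coefficient vectors of all $u_I$ and of the constant function~$1$. By Lemma~\ref{lem:algebra}~iii), these signs determine the faces of $Q_0$, the formulas for the elements of $U$, the cells, and $\Sigma$.

\smallskip
\noindent\textbf{Second part.} This is a sequence of masks $\pi_{r+1},\dots,\pi_n$, defined recursively. When the masks up to $\pi_i$ are known, give $u\in U$ the weight $2^b$, where $b$ is the number of these masks with a star at $u$. Let $W_i$ be the total weight and $w_i$ the corresponding probability measure. In particular, $w_r$ is uniform. Then $\pi_{i+1}$ is the first mask in $\Pi(\Sigma,w_i)$ that covers $\sigma(p_{i+1})$ and satisfies \eqref{eq:mask}.

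\smallskip
We call $Q$ \defn{well labeled} if \eqref{eq:net} holds and each $u\in U$ is a star of at most $\log^9n$ of the masks.

\begin{proposition}\label{prop:record}
There is a number $M$ with $n^m\leq M\leq n^m(\log n)^{O(1)}$ such that the following hold.
\begin{enumerate}
\item Every $d$-polytope with $n$ vertices can be well labeled in at least $(n-r)!/2$ ways.
\item The number of records is $\lesssim n^{mn}$.
\item For each record, there are at most $M$ polynomials of degree $O(1)$ on $\R^{dn}$ whose signs at $(p_1,\dots,p_n)$ determine the labeled type of any well labeled polytope with this record.
\item For each record, at most $M$ subsets of $[n]$ occur as facets of well labeled simplicial polytopes with this record.
\end{enumerate}
\end{proposition}

\begin{proof}
i) Fix $p_1,\dots,p_r$ with \eqref{eq:net}, and order the other vertices uniformly at random. Put $\varepsilon_i=w_{i-1}(\sigma(p_i)^-)$ for $i>r$. The measure $w_{i-1}$ depends only on $p_1,\dots,p_{i-1}$, and each $u\in U$ is negative on at most $\log^4n$ vertices. Hence the expectation of $\varepsilon_i$ is at most $(\log^4n)/(n-i+1)$. By Markov's inequality, $\sum_i\varepsilon_i\leq4\log^5n$ for at least half of the orders. Since $W_i=W_{i-1}(1+w_{i-1}(\pi_i^*))$, inequality \eqref{eq:mask} gives for these orders
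\[
\log W_n\leq\log|U|+(4\log^5n+1)\log^3n=O(\log^8n).
\]
If $u$ is a star of $b$ masks, then $2^b\leq W_n$. So $b\leq\log^9n$.

ii) The first part is a sign vector of $n^{O(1)}$ polynomials of bounded degree in $dr$ variables. By Lemma~\ref{lem:algebra}~i), there are $n^{O(r)}=2^{O(n)}$ possibilities. Each mask is taken from a set of size at most $n^m\log^3n$, which is determined by the first part and the earlier masks.

iii) The faces of $Q$ are the zero sets of the affine functions that are nonnegative at all $p_i$. Each such function lies in a cell. Fix a cell with generators $u_0,\dots,u_d$. Let $J$ be the set of those $i>r$ for which $\pi_i$ has a star at one of the generators. Then $|J|\leq(d+1)\log^9n$.

Consider $h=\sum_j\alpha_ju_j$ with $\alpha\geq0$. For $i\notin J$, all $u_j(p_i)$ are nonnegative, and the record says which of them vanish. So $h(p_i)\geq0$, and the support of $\alpha$ decides whether $h(p_i)=0$. The values $h(p_i)$ with $i\in J$ form the vector $A\alpha$, where $A=(u_j(p_i))_{i\in J,\,0\leq j\leq d}$. Apply Lemma~\ref{lem:algebra}~iii) to the identity matrix stacked on $A$. It shows that the signs of all minors of $A$ determine the possible sign vectors of $(\alpha,A\alpha)$, and therefore the faces of $Q$ that arise from this cell.

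The matrix $A$ has $(\log n)^{O(1)}$ minors. They are polynomials of bounded degree in $p_1,\dots,p_n$, specified by the record. We take their union over the $O(n^m)$ cells.

iv) By the argument for iii), a facet with $d$ vertices is determined by a cell, the support of $\alpha$, and at most $d$ elements of $J$.
\end{proof}

Since $n!/(n-r)!\leq n^r\leq e^n$, part i) has the following consequence. To bound the number of labeled types in a class of polytopes, it suffices, up to a factor $2e^n$, to count the types of its well labeled members. We use this in both proofs below.

\subsection{Vertices on a hypersurface}

\begin{theorem}\label{thm:hyper}
Let $0\leq j\leq n$ and $1\leq\delta\leq(n/\log n)^{1/d}$ be integers. The number of labeled types of $d$-polytopes with $n$ vertices that have a realization with at least $j$ vertices on a hypersurface of degree at most $\delta$ is
\[
\lesssim\delta^{dn}\,n^{cn-(m-1)j}.
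\]
\end{theorem}

\begin{proof}
The polynomials $f$ of degree at most $\delta$ on $\R^d$ form a space of dimension $B=\binom{\delta+d}d=O(n/\log n)$, which we equip with a Euclidean norm. Fix a record and a $j$-set $S\subseteq[n]$, and put
\[
Z=\{(p_1,\dots,p_n,f)\in\R^{dn+B}:\ \|f\|^2=1,\ f(p_i)=0\text{ for }i\in S\}.
\]
The zero set of each $f\neq0$ has dimension at most $d-1$. Thus $\dim Z\leq D:=dn-j+B$, and $n\leq D\leq(d+1)n$. By Lemma~\ref{lem:algebra}~i), the polynomials of Proposition~\ref{prop:record}~iii) have at most
\[
(4eM/D)^D\,O(\delta)^{dn+B}\lesssim n^{(m-1)(dn-j)}\,\delta^{dn}
\]
sign vectors on $Z$. There are at most $2^n$ sets $S$, and the number of records is $\lesssim n^{mn}$.
\end{proof}

\subsection{Faces tangent to a sphere}

\begin{theorem}\label{thm:k}
For $1\leq k\leq d-2$, the number of labeled types of $k$-scribable simplicial $d$-polytopes with $n$ vertices is $\lesssim n^{(c-m+1)n}$.
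\end{theorem}

\begin{proof}
Let $Q$ be simplicial, $k$-scribed and well labeled. List its facets so that each one after the first is adjacent to an earlier one. Keep the first facet and those that bring a new vertex. This gives $j=n-d+1$ facets $F_1,\dots,F_j$, where $F_t$ has exactly one vertex $v_t$ outside $F_1\cup\dots\cup F_{t-1}$ for $t\geq2$. Let $v_1$ be any vertex of $F_1$. Once the record is fixed, Proposition~\ref{prop:record}~iv) leaves at most $\binom Mj\lesssim n^{(m-1)n}$ possibilities for the set $\{F_1,\dots,F_j\}$. Fix one.

Let $\beta$ be the Lorentz form on $\R^{d+1}$ with $\beta(\hat p,\hat p')=\langle p,p'\rangle-1$. For $G\subseteq[n]$, let $\gr(G)$ be the Gram determinant of the vectors $\hat p_i$, $i\in G$, with respect to $\beta$. For affinely independent points, it vanishes exactly if their affine hull is tangent to the unit sphere. The affine hull of a $(k-1)$-face of $Q$ misses the sphere. So, for every $t$,
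\begin{itemize}
\item $\gr(G)=0$ for all $(k+1)$-subsets $G$ of $F_t$, and
\item $\Delta_t\neq0$, where $\Delta_t$ is the squared volume of the simplex $F_t$ times the product of $\gr(G)$ over all $k$-subsets $G$ of $F_t$.
\end{itemize}
We write the second condition as $y_t\Delta_t=1$ with a new variable $y_t$. These equations have bounded degree and define an algebraic set $Z\subseteq\R^{dn+j}$.

We claim that $\dim Z\leq dn-2j$. Suppose that the points of $F_t\setminus\{v_t\}$ are given, as part of a point of $Z$, and let $G$ be a $k$-subset of them. As a function of $\hat p_{v_t}$, the determinant $\gr(G\cup\{v_t\})$ equals $\gr(G)$ times the $\beta$-square of the component of $\hat p_{v_t}$ orthogonal to the span of $G$. This is a quadratic form of rank $d+1-k\geq3$, so it is irreducible, and its radical is the span of $G$. Since $1\leq k\leq d-2$, there are at least two choices of $G$, and they have different spans. Thus $p_{v_t}$ lies on two distinct irreducible quadrics, that is, in a set of dimension at most $d-2$. Adding the points $p_{v_1},\dots,p_{v_j}$ one at a time proves the claim.

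By Lemma~\ref{lem:algebra}~i), the number of sign vectors on $Z$ of the polynomials of Proposition~\ref{prop:record}~iii) is $\lesssim n^{(m-1)(d-2)n}$. Multiplying by $n^{(m-1)n}$ and by $n^{mn}$ gives the theorem.
\end{proof}

\section{Many polytopes, on and off the sphere}\label{sec:lower}

In this section, we prove the lower bounds.

\begin{theorem}\label{thm:lower}
The number of labeled types of simplicial $d$-polytopes with $n$ vertices is $\gtrsim n^{cn}$. The number of inscribable ones is $\gtrsim n^{(c-m+1)n}$.
\end{theorem}

We fix a \emph{frame} of $o(n)$ vertices, which acts as a measuring device. Each of the other vertices, called a \emph{probe}, chooses one of about $n^m$ rough positions. The combinatorial type then registers each of its $d$ coordinates on a scale with about $n^{m-1}$ marks. On a sphere, $d-1$ of these coordinates remain free.

\subsection{The frame and the probes}
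We describe the vertices as affine functions. Use coordinates $(x_i,y_i)$, $i\in[m]$, on $\R^d$, together with a coordinate $z$ if $d$ is odd. For even $d$, everything involving $z$ or $\nu$ is to be omitted. Identify the function
\[
h=1+\sum_{i=1}^m(\lambda_iy_i-2\mu_ix_i)+\nu z
\]
with the point $(\lambda,\mu,\nu)\in\R^d$. Given $n$ such functions, suppose that $d$ of them have a unique common zero, and that all the others are positive there. We call this zero a \defn{witness}. The $d$ functions then form a facet of the convex hull of all $n$, and they still do so after a small perturbation.

For $\tau>0$, let
\[
t_{i,\tau}:=(y_i-2\tau x_i+\tau^2)/\tau^2.
\]
In the $(x_i,y_i)$-plane, this function vanishes on a tangent of the parabola $y_i=x_i^2$. The tangents with parameters $\rho$ and $\rho'$ meet in the corner $\cor(\rho,\rho'):=\bigl((\rho+\rho')/2,\ \rho\rho'\bigr)$, where
\begin{equation}\label{eq:corner}
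t_{i,\tau}=(\tau-\rho)(\tau-\rho')/\tau^2.
\end{equation}

Let $L=\lceil\log^2n\rceil$, and let $N$ be a multiple of $L+1$ with $N\sim n/\log n$. We use two small positive numbers: $\eta$ is chosen in terms of $n$, and $\varepsilon$ is chosen last. The \defn{frame} consists of $1+z$, $1-z$ and, for each $i\in[m]$, the functions $t_{i,\tau}$ with
\[
\tau\in\{1,2,\dots,3N+2\}\quad\text{or}\quad\tau\in\varepsilon\eta^i\cdot\{\tfrac12,\tfrac32,\dots,N+\tfrac12\}.
\]
We give these functions fixed labels. The remaining $n'=n-O(n/\log n)$ labels are the \defn{probes}.

Assign to each probe $v$ an \defn{address} $a(v)\in[N]^m$, subject to two rules. Each number occurs at most $L$ times in each position, and two addresses agree in at most one position. If we choose the addresses one at a time, then at each step the rules exclude at most $m(n/L)N^{m-1}+\binom m2nN^{m-2}=o(N^m)$ addresses. So there are at least
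\begin{equation}\label{eq:addresses}
(N^m/2)^{n'}\gtrsim n^{mn}
\end{equation}
assignments. The function of the probe $v$ is
\[
h_v:=h_v^0+\varepsilon\ell_v,\qquad h_v^0:=1+\sum_{i=1}^m\bigl(t_{i,3a_i(v)}-1\bigr),
\]
where the linear form $\ell_v$ is specified below and stays bounded as $\varepsilon\to0$.

For $i\in[m]$, $a\in[N]$ and a choice of sign, the \defn{station} $X(i,a,\pm)$ is the point with
\[
(x_i,y_i)=\cor(3a,3a\pm1),\qquad(x_j,y_j)=(0,0)\text{ for }j\neq i,\qquad z=-1.
\]
If $d$ is odd, each $X(1,a,-)$ has a twin with $z=+1$, which is also a station. A probe $v$ \defn{visits} the stations with indices $(i,a)$ for which $a_i(v)=a$. At such a station $h_v^0$ vanishes, and at every other station it is positive, by \eqref{eq:corner}. Each probe visits $d$ stations. They form a basis of $\R^d$, because $\cor(\tau,\tau+1)$ and $\cor(\tau,\tau-1)$ are linearly independent. Hence we may prescribe the values of $\ell_v$ at the stations that $v$ visits.

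\subsection{Reading a station}
Fix a station $X$ with indices $(i,a,\pm)$, and let $G=[N]^{[m]\setminus\{i\}}$. For $g\in G$, let $R(X,g)$ consist of the following $d-1$ frame functions:
\begin{itemize}
\item the function $t_{i,3a\pm1}$;
\item for each $j\neq i$, the two functions $t_{j,\tau}$ with $\tau=\varepsilon\eta^j(g_j-\frac12)$ and $\tau=\varepsilon\eta^j(g_j+\frac12)$;
\item the one of $1+z$ and $1-z$ that vanishes at $X$.
\end{itemize}
For a visitor $v$ of $X$, put
\[
\phi_v(g):=\sum_{j\neq i}\frac{2\eta^jg_j}{3a_j(v)},
\]
and call $\phi_v(g)-\ell_v(X)$ the \defn{score} of $v$ at $g$. We count the frame function $t_{i,3a}$ as a further visitor $v_0$, with $h_{v_0}=t_{i,3a}$, $\phi_{v_0}=0$ and $\ell_{v_0}=0$. A visitor \defn{wins} at $g$ if its score is larger than all other scores.

\begin{lemma}\label{lem:read}
Suppose that $v$ wins at $g$. For small $\varepsilon$, both $R(X,g)\cup\{h_v\}$ and $R(X,g)\cup\{t_{i,3a\pm2}\}$ have witnesses.
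\end{lemma}

\begin{proof}
The common zero set of $R(X,g)$ is a line. On this line, $x_j=\varepsilon\eta^jg_j$ and $y_j=O(\varepsilon^2)$ for $j\neq i$. Here and in the rest of the proof, $\varepsilon\to0$ with all other choices fixed. For $j\neq i$, the functions $t_{j,\tau}$ of the frame that are not in $R(X,g)$ are positive on the line by \eqref{eq:corner}. So is the unused one of $1\pm z$.

Parametrize the line by $t_{i,3a}=\varepsilon\xi$. For bounded $\xi$, the corresponding point is $X+O(\varepsilon)$. There, the probes that do not visit $X$ are positive, and so are the frame functions $t_{i,\tau}$ other than the two that vanish at $X$. For a visitor $u$, we have
\[
h_u=\varepsilon\bigl(\xi-\phi_u(g)+\ell_u(X)\bigr)+O(\varepsilon^2).
\]
Thus $h_v$ has a unique zero on the line, where $\xi$ is the score of $v$ up to $O(\varepsilon)$. All other visitors are positive at this zero, so it is the first witness.

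The second witness is the point of the line with $(x_i,y_i)=\cor(3a\pm1,3a\pm2)$. The two parameters are consecutive integers, and neither is divisible by $3$. By \eqref{eq:corner}, all other frame functions and all probes are positive there for small $\varepsilon$.
\end{proof}

A ridge lies in exactly two facets, so the labeled type of the convex hull determines the winner at $g$. We now choose the values $\ell_v(X)$ so that the winners carry many independent choices.

The probes that visit $X$ agree in position $i$ of their addresses, so they differ in every other position. Let $j_0$ be the smallest index other than $i$. Order these probes as $v_1,\dots,v_b$ by decreasing $a_{j_0}$; here $b\leq L$. For $1\leq s\leq b$, put
\[
\psi_s:=\phi_{v_s}-\phi_{v_{s-1}}.
\]
In $\psi_s$, the coefficient of $g_j$ is $\eta^j$ times a nonzero number that does not depend on $\eta$, and this number is positive for $j=j_0$. We fix $\eta$ so small that, for all assignments of addresses and all stations, $\psi_s$ is injective on $G$ and $\psi_s(g)<\psi_s(g')$ whenever $g_{j_0}<g'_{j_0}$.

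Cut $G$ into slabs $G_0,\dots,G_L$ of equal size by increasing $g_{j_0}$. For $1\leq s\leq b$, choose an arbitrary \defn{mark} $\gamma_s\in G_s$. Let $\theta_s<\psi_s(\gamma_s)$ be larger than all smaller values of $\psi_s$ on $G$, and prescribe
\[
\ell_{v_s}(X):=\theta_1+\dots+\theta_s.
\]

\begin{lemma}\label{lem:marks}
There is a winner at every $g\in G$, and every visitor wins somewhere. For $1\leq s\leq b$, the mark $\gamma_s$ is the unique minimizer of $\psi_s$ among the points where $v_s$ wins.
\end{lemma}

\begin{proof}
The score of $v_s$ exceeds that of $v_{s-1}$ by $\psi_s(g)-\theta_s$. This difference is never zero. It is negative on the slabs before $G_s$ and positive on the slabs after $G_s$. Hence $v_0$ wins on $G_0$, and $v_b$ wins on the slabs after $G_b$. On $G_s$ with $1\leq s\leq b$, the winner is $v_s$ if $\psi_s(g)\geq\psi_s(\gamma_s)$, and it is $v_{s-1}$ otherwise.
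\end{proof}

\subsection{Counting the types}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\textbf{Off the sphere.} Choose the addresses, and choose marks at all stations. This determines all $\ell_v$. Take $\varepsilon$ so small that Lemma~\ref{lem:read} applies to all $X$ and $g$. Then perturb the $n$ points into general position, keeping all facets given by that lemma. Every label occurs in one of these facets, so the convex hull is a simplicial $d$-polytope with $n$ vertices.

Its labeled type determines all winners. By Lemma~\ref{lem:marks}, it therefore determines the visitors of each station, hence the addresses, hence the functions $\psi_s$, and finally the marks. So different choices give different types. Each probe has $d$ marks, each chosen from $N^{m-1}/(L+1)$ points. By \eqref{eq:addresses}, the number of types is at least
\[
(N^m/2)^{n'}\bigl(N^{m-1}/(L+1)\bigr)^{dn'}\gtrsim n^{cn}.
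\]

\textbf{On the sphere.} Discard the stations $X(m,a,+)$, and choose marks only at the others. Each probe now has $d-1$ marks, and the value of $\ell_v$ at $X(m,a_m(v),+)$ is free. We use this value to put $h_v$ on the quadric
\[
q:=\sum_{i=1}^m(\mu_i^2-\lambda_i)=0,
\]
which contains the frame and all $h_v^0$. Write $\tau_i=3a_i(v)$ and $\ell_v=\sum_i(\lambda_i'y_i-2\mu_i'x_i)+\nu'z$. Let $Y$ be the point with $(x_i,y_i)=(1/\tau_i,1)$ for all $i$, and with $z=0$. Then
\[
q(h_v)/\varepsilon=-\ell_v(Y)+\varepsilon\sum_i(\mu_i')^2.
\]
We have $(1/\tau,1)=\bigl(\cor(\tau,\tau+1)+\cor(\tau,\tau-1)\bigr)/(2\tau^2)$. So, when $Y$ is expanded in the basis of stations visited by $v$, the discarded station has coefficient $1/(2\tau_m^2)\neq0$. By the implicit function theorem, $q(h_v)=0$ can be solved for the free value, and the solution stays bounded as $\varepsilon\to0$. Hence Lemma~\ref{lem:read} still applies at all remaining stations. Fix such an $\varepsilon$.

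For $\kappa>0$, the equation $q+\kappa\bigl(\nu^2+\sum_i\lambda_i^2\bigr)=0$ defines an ellipsoid. Since $\partial q/\partial\lambda_1=-1$, each of the $n$ points has distance tending to zero from this ellipsoid as $\kappa\to0$. For small $\kappa$, we can thus move the points into general position on the ellipsoid, keeping all facets given by Lemma~\ref{lem:read}. An affine image of their convex hull is an inscribed simplicial polytope with $n$ vertices.

For each $i$, every probe still visits a remaining station with first index $i$. So the type again determines the addresses and the marks, and the number of types is at least
\[
(N^m/2)^{n'}\bigl(N^{m-1}/(L+1)\bigr)^{(d-1)n'}\gtrsim n^{(c-m+1)n}.\qedhere
\]
\end{proof}

\section{The typical $d$-polytope with $n$ vertices}\label{sec:typical}

We now compare the bounds of the previous sections. As explained in Section~\ref{sec:background}, it is enough to do so for labeled types.

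\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Theorem~\ref{thm:hyper} with $\delta=2$. For $j=0$, it shows that the number of all types is $\lesssim n^{cn}$. For $j=n$, it shows that the number of inscribable types is $\lesssim n^{(c-m+1)n}$. By Theorem~\ref{thm:lower}, simplicial polytopes attain both bounds. So the proportion is $n^{-(m-1)n}$ up to a factor $(\log n)^{O(n)}$, in both classes. Dividing by $n!$ gives $n^{(c-m+o(1))n}$ unlabeled inscribable types, and $c-m=d(m-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Theorems~\ref{thm:hyper} and~\ref{thm:lower}, and since $m\geq2$, there is a constant $C_0\geq1$ with the following property. In either class, the proportion of types that can be realized with at least $j$ vertices on a hypersurface of degree at most $\delta$ is at most
\[
(\log n)^{C_0n}\,\delta^{dn}\,n^{-j}.
\]
Let $C=C_0+1$. For i), take $j=n$ and $\delta=\lfloor n^{1/d}/(\log n)^C\rfloor$. For ii), take $\delta=2$ and $j=\lceil Cn\log\log n/\log n\rceil$. In both cases, the bound tends to zero faster than any power of $n$.
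\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
The case $k=0$ is Theorem~\ref{thm:A}. For $1\leq k\leq d-2$, divide the bound of Theorem~\ref{thm:k} by the first bound of Theorem~\ref{thm:lower}. For $k=d-1$, Theorem~\ref{thm:C} gives a proportion $\lesssim n^{-(c-d)n}$, and $c-d=m+d(m-2)\geq m$. The statement on simple polytopes follows by Lemma~\ref{lem:classic}~i).
\end{proof}

\section{Open Questions}\label{sec:questions}

We have no lower bound that matches Theorem~\ref{thm:C}. A simple inscribed polytope with many more than $dn$ vertices satisfies far more equations than it has parameters, so the true number may be much smaller.

\begin{question}
Is the number of unlabeled inscribable simple $d$-polytopes with $n$ facets at most exponential in $n$?
\end{question}

Theorems~\ref{thm:A} and~\ref{thm:B} cover all polytopes, but we proved Theorem~\ref{thm:D} only for simplicial ones. For instance, Section~\ref{sec:circ} uses that any $d-1$ facets through a vertex of a simple polytope meet in an edge.

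\begin{question}
Does the proportion of circumscribable types among all $d$-polytopes with $n$ vertices tend to zero?
\end{question}

Finally, our proofs only count. They give no combinatorial reason why a particular polytope fails to be inscribable, as the obstructions of \cite{Steinitz,GZ,DLLSSZ} do. In dimension three, a single obstruction of bounded size accounts for almost all simplicial polytopes.

\begin{question}
For $d\geq4$, is there a finite simplicial complex that occurs in the boundary of almost every simplicial $d$-polytope, but in the boundary of no inscribed one?
\end{question}

\end{document}
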